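# Selmer groups of Siegel threefolds at non-critical integers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\pi$ be a cohomological cuspidal representation of $\mathrm{GSp}(4)$ which is not a lift from a smaller group. At every non-critical integer left of the centre, with two exceptions, we prove for all but finitely many primes that the order of vanishing of the degree four $L$-function of $\pi$ is the dimension of the Bloch–Kato Selmer group, and that the Tate–Shafarevich group is trivial. No ordinarity is assumed. In particular, the Selmer group of the motive whose regulator was computed by Lemma is a line.

## 1. Introduction

Dirichlet's unit theorem has two halves: a number field has as many independent units as the zero of its zeta function at the origin predicts, and it has no more. The conjectures of Beilinson and Bloch–Kato extend both halves to all motives. If $V$ is the $p$-adic realization of a motive of positive weight, the units are replaced by a Selmer group, and one expects [BK], [FP] that
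$$\dim H^1_f(\mathbb Q,V^\vee(1))=\operatorname{ord}_{z=0}L(V,z).\tag{1}$$
The lower bound follows from an Euler characteristic formula. The difficulty is the upper bound, which is equivalent to $H^1_f(\mathbb Q,V)=0$.

Let $\pi$ be a cuspidal automorphic representation of $\mathrm{GSp}(4)$ over $\mathbb Q$, with $\pi_\infty$ the holomorphic discrete series of Harish-Chandra parameter $(k+2,k'+1)$, where $k\ge k'\ge0$. Its spin Galois representations $W_\lambda$ have Hodge–Tate weights $0,k'+1,k+2,k+k'+3$. The non-critical integers left of the centre are the $m\le k'+1$. Lemma constructed motivic cohomology classes on the Siegel threefold which account for the simple zeros at $1\le m\le k'+1$. For $m=2$, under conditions on the weights, he proved that their regulator is non-zero and related it to the $L$-value [Le]. Here we prove the other half.

**Theorem 1.1.** *Assume that $\pi$ is not CAP, endoscopic, an automorphic induction or a symmetric cube. Let $m\le k'$ be a non-zero integer. For all but finitely many primes $\lambda$ of the coefficient field,*
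$$\dim H^1_f(\mathbb Q,W_\lambda^\vee(1-m))=\operatorname{ord}_{z=m}L(W_\lambda,z)=\begin{cases}1&\text{if }1\le m\le k',\\2&\text{if }m<0,\end{cases}$$
*and the Tate–Shafarevich group of a lattice in $W_\lambda^\vee(1-m)$ is zero.*

**Corollary 1.2.** *Let $M(\pi_f,W)$ be the motive of the main theorem of [Le], with $\pi$ as above. For all but finitely many $\lambda$, the Selmer group of its $\lambda$-adic realization has dimension one.*

Thm. 1.1 is the case $n=4$ of the following result.

**Theorem 1.3.** *Let $n$ be a multiple of $4$ and let $\Pi$ be a regular algebraic cuspidal representation of $\mathrm{GL}(n)$ over $\mathbb Q$. Assume that its Galois representations $V=V_\lambda$ are symplectic with odd multiplier. Let $s$ be their weight and $h_1,\dots,h_n$ their Hodge–Tate weights. Assume that:*

- *no $h_i$ is zero,*
- *the number $r$ of indices with $0<h_i<s/2$ is positive.*

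*Then, for all but finitely many of the primes $\lambda\mid p$ at which the residual image contains $\mathrm{Sp}_n(\mathbb F_p)$, and for a stable lattice $\Lambda\subset V$, we have*
$$H^1_f(\mathbb Q,V/\Lambda)=0.$$
*For these $\lambda$, both sides of (1) equal $r$, and the Tate–Shafarevich group of $\Lambda^\vee(1)$ is zero.*

We add some comments on the scope of these results.

- At non-critical points, (1) is due to Soulé for Tate motives [So]. Jannsen formulated the general vanishing conjecture for large twists [Ja]. For modular forms and a fixed $p$, Kato's Euler system gives (1) outside an unspecified finite set of twists [Ka].
- For $\mathrm{GSp}(4)$, Loeffler, Skinner and Zerbes made Lemma's classes into an Euler system [LSZ], and Loeffler and Zerbes deduced results at critical integers for ordinary primes [LZ]. At a given non-critical integer, that method needs the étale class, or a $p$-adic $L$-value outside the range of interpolation, to be non-zero. This is not known. See [Sw] for the central point and [NT], [AHTW] for adjoint representations.
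- We do not treat $m=0$ or $m=k'+1$, and the exceptional set of primes depends on $m$. We neither use nor prove that the étale realizations of Lemma's classes are non-zero.

The proof uses the cohomology of a ball quotient of dimension $n+1$, localized at a twist of the Eisenstein parameter $1\oplus V\oplus\nu$, where $\nu$ is the multiplier. Such parameters usually serve to construct Selmer classes, as in [BC]. We use them to bound Selmer groups, in three steps.

The first is an exact sequence which combines Mazur's principle [Ri] with half of Ihara's lemma. Related results are in [Bo2] and [Ya], but we need a form suited to reducible residual representations. The second is to impose Steinberg ramification at auxiliary primes, in the manner of Ramakrishna and Khare [Kh]. There is one such prime for each dimension of the Selmer groups of $\bar V$ and $\bar V^\vee$. The third is a dimension count with Taylor–Wiles primes. Each Steinberg prime lowers the dimension of the reducible locus by one, an idea found in [SW] and [Th]. On the other hand, this locus is cut out by equations which come from the Selmer group of $\bar V^\vee$ alone. No room is left for that of $\bar V$.

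Section 2 fixes notation. Section 3 describes the cohomology of the ball quotient and section 4 proves the exact sequence. The auxiliary primes are chosen in section 5 and the congruences are produced in section 6. Section 7 contains the dimension count.

## 2. Notations and conventions

**2.1.** Frobenius elements are geometric, and $\mathbb Q_p(-1)$ has weight $2$ and Hodge–Tate weight $1$. Complex conjugation is $c$. Let $E$ be a sufficiently large number field, $\mathcal O$ the ring of integers of $E_\lambda$, $\varpi$ a uniformizer and $\mathbb F$ the residue field. A bar denotes reduction. If $M$ is a finitely generated $\mathcal O$-module on which a chosen Frobenius lift acts, $M_\alpha$ is the generalized eigenspace for $\alpha\in\mathbb F$.

We fix $\Pi$ as in Thm. 1.3. The multiplier is $\nu=\omega(-s)$ for a Dirichlet character $\omega$. The $h_i$ are distinct and symmetric about $s/2$, so $s\ge3$. Throughout, the residual image contains $\mathrm{Sp}_n(\mathbb F_p)$ and $p$ is *large*. This means that $p$ exceeds a bound depending only on $\Pi$ and on the choices of 2.2 and 3.1, which are made independently of $\lambda$.

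**2.2.** Let $S$ be the set of primes where $\Pi$ ramifies. Choose a prime $\ell_0\equiv-1 \pmod{8\prod_{\ell\in S}\ell}$ and put $K=\mathbb Q(\sqrt{-\ell_0})$, so that the primes of $S$ split in $K$. Put $N=n+2$ and $d=N-1$.

By [CHT] Lem. 4.1.4 there is an algebraic Hecke character $\chi$ of $K$, unramified at inert primes, with $\chi\chi^c\nu=E_\lambda(-d)$. Add to $S$ the split primes where $\chi$ ramifies. Define representations of $G_K$ by
$$\rho_0=\chi,\qquad\rho_1=\chi\otimes V,\qquad\rho_2=\chi\nu,\qquad\rho=\rho_0\oplus\rho_1\oplus\rho_2 .$$
Then $\rho_j^c\simeq\rho_{2-j}^\vee(-d)$. The Hodge–Tate weights of $\rho$ are distinct, and $2r$ of them lie between those of $\rho_0$ and $\rho_2$. A prime is *good* if it splits in $K$ and is not in $S\cup\{p\}$.

**Lemma 2.1.**

1. *The image of $G_{K^{\rm ab}}$ on $\bar V$ contains $\mathrm{Sp}_n(\mathbb F_p)$.*
2. *Let $q\in\mathbb F_p^\times$ be a $2\operatorname{ord}(\omega)$-th power and let $x\in\mathrm{GSp}_n(\mathbb F_p)$ have multiplier $q^s$. Some $\gamma\in G_K$ acts by $q$ on $\mathbb F(-1)$ and by $x$ on $\bar V$.*
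3. *Some $\gamma\in G_K$ acts by $-1$ on $\mathbb F(-1)$ and on $\bar\nu$, and has no eigenvalue $\pm1$ on $\bar V$.*

*Proof.* By [ADW], in a suitable basis the image lies between $\mathrm{Sp}_n(\mathbb F')$ and $\overline{\mathbb F}^\times\mathrm{GSp}_n(\mathbb F')$ for a finite field $\mathbb F'$. The group $\mathrm{Sp}_n(\mathbb F')$ is perfect, so it lies in the image of $G_{K^{\rm ab}}$. This gives (1). The field $K$ is ramified at $\ell_0$, hence linearly disjoint from $\mathbb Q(\bar V,\mu_p)$.

If $\omega(\gamma_0)=1$, then $\gamma_0^2$ acts through $\mathrm{GSp}_n(\mathbb F')$. Multiplying such a square by an element of $\mathrm{Sp}_n(\mathbb F')$ gives (2). Multiplying $c$ by one gives (3). ∎

**Lemma 2.2.**

1. *For $\ell\in S$ and $W=V$, $V^\vee$ or $\operatorname{End}V$, we have $\dim\bar W^{I_\ell}=\dim W^{I_\ell}$.*
2. *We have $H^2(K_v,\operatorname{End}\bar V)=0$ for $v$ above $S\cup\{\ell_0\}$, and $H^2(K_v,\bar V)=H^2(K_v,\bar V^\vee)=0$ for $v\mid\ell_0$.*

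*Proof.* The polarized representation $\bar\rho_1$ is irreducible over $K(\mu_p)$ and has an automorphic Fontaine–Laffaille lift. It therefore has an automorphic lift of the same weight, unramified outside $S\cup\{\ell_0,p\}$ and crystalline at $p$, on any prescribed components of the local lifting rings at $S\cup\{\ell_0\}$. This is [BGGT] Thm. 4.4.1, as extended to non-split places in [BG] §5. At $S$ we prescribe the minimally ramified component of [CHT] §2.4.4.

The resulting cusp forms have bounded conductor, so they range over a finite set as $\lambda$ varies. For large $p$ the lift is therefore $\rho_1$ itself. Thus $V$ is minimally ramified: its monodromy operators have a Jordan basis over $\mathcal O$. This gives (1).

By local duality, the groups in (2) vanish unless Frobenius has the eigenvalue $1$ on the inertia invariants of $\operatorname{End}\bar V(1)$, $\bar V^\vee(1)$ or $\bar V(1)$. By (1), the eigenvalues are reductions of algebraic numbers independent of $\lambda$. By purity [Ca] these have weights $\le-2$, $-s-2$ and $s-2$ respectively. So they differ from $1$. ∎

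**2.3.** For $j=0,2$ put $W_j=\operatorname{Hom}(\bar\rho_j,\bar\rho_1)$, so that $W_0=\bar V$ and $W_2=\bar V^\vee$. Let $\mathrm{Sel}(W_j)\subset H^1(K,W_j)$ consist of the classes which are unramified away from $p$ and Fontaine–Laffaille at $p$. Let $\mathrm{Sel}^\perp(W_j)\subset H^1(K,W_j^\vee(1))$ be the dual Selmer group.

In the Greenberg–Wiles formula, the infinite place contributes $-n$. The places above $p$ contribute $2\#\{h_i<0\}$ for $W_0$ and $2\#\{h_i>0\}$ for $W_2$ ([BK] Lem. 4.5). As no $h_i$ is zero,
$$\dim\mathrm{Sel}^\perp(W_0)+\dim\mathrm{Sel}^\perp(W_2)=\dim\mathrm{Sel}(W_0)+\dim\mathrm{Sel}(W_2).\tag{2}$$

## 3. Cohomology of a ball quotient

### 3.1. The Shimura variety

Since $N\equiv2\pmod4$, there is a hermitian space over $K$ of signature $(d,1)$ which is split at every finite place. This is the only use of the hypothesis $4\mid n$. Let $G$ be its unitary group. Let $\xi$ be the algebraic representation of $G$ which corresponds to the Hodge–Tate weights of $\rho$.

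For $\ell\in S$, let $\tau_\ell$ be the Schneider–Zink type of $\mathrm{GL}_N(\mathbb Z_\ell)$ attached to the inertial type of $\rho$, monodromy included ([Sh] Thm. 3.7). A tempered representation with this inertial type contains $\tau_\ell$. One which contains $\tau_\ell$ has the same semisimple inertial type, and its monodromy lies in the closure of the orbit of that of $\rho$.

The *base level* is hyperspecial away from $\ell_0$. At $v\mid\ell_0$, consider the packets with parameter $\phi\oplus\phi^{c\vee}(-d)$, where $\phi$ is a sum of unramified twists of $\chi_v$. They lie in a single principal series Bernstein component. We take the level at $\ell_0$ neat, and small enough to fix a vector in all their members.

All our levels differ from the base level only at good primes. We write $Y/K$ for the Shimura variety of $G$ at such a level. It has dimension $d$. Let $\mathcal L$ be the local system given by a lattice in $\xi\otimes\bigotimes_\ell\tau_\ell^\vee$.

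For a place $w$ above a good prime $q$ of hyperspecial level, let
$$P_w(X)=\sum_{i=0}^N(-1)^iq^{i(i-1)/2}T_{w,i}X^{N-i}$$
be the Hecke polynomial. Let $\mathfrak m$ be the maximal ideal of the Hecke algebra modulo which $P_w$ is the characteristic polynomial of $\bar\rho(\mathrm{Frob}_w)$. We omit finitely many $w$ when convenient. Poincaré duality replaces $\rho$ by $\rho^c$, which has the same shape, so every statement below has a dual version.

The interior cohomology in degree $d$ is a semisimple Hecke module. In sections 3 to 7, $\pi$ denotes a representation of $G(\mathbb A_f)$ and $H[\pi]$ its multiplicity space. We use the endoscopic classification [Mok], [KMSW], completed by [AGIKMS] and [HD], through the following facts.

**(A1)** If $H[\pi]\ne0$, there is a semisimple representation $r_\pi$ of $G_K$ with $r_\pi^c\simeq r_\pi^\vee(-d)$ whose Frobenius polynomials are the $P_w$. Either $r_\pi$ contains $\sigma\oplus\sigma(-1)$ for some $\sigma\neq0$, or the parameter of $\pi$ is generic. In the second case, $r_\pi$ is pure and has the Hodge–Tate weights of $\rho$. It is unramified, or crystalline above $p$, wherever $\pi$ is unramified. At split places, $\pi$ is tempered and corresponds to $r_\pi$ under the local Langlands correspondence [Ca].

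**(A2)** For a generic parameter, $\dim H[\pi]\le N$. If the parameter has the infinitesimal character prescribed by $\xi$ and is a sum of two cuspidal representations, then $H[\pi]\ne0$ for every $\pi$ in the product of the finite local packets. Indeed, multiplicities are at most one. There are $N$ discrete series in the archimedean packet, each contributes a line, and both possible signs occur among them.

**(A3)** For a generic parameter, every irreducible constituent of $H[\pi]$ is a constituent of $r_\pi$.

The last fact follows from Morel's formula for the similitude group ([Mor] Thm. 7.2.2). It expresses the trace of Frobenius on the $\pi$-part of intersection cohomology as a linear combination of terms coming from iterated endoscopic groups. In signature $(d,1)$, each term is the trace on the Galois representation of one unitary factor, which is a summand of $r_\pi$, twisted by a fixed character. That character disappears on passing to $G$ through $\operatorname{Res}_{K/\mathbb Q}\mathbb G_m\times G\to\mathrm{GU}$. Only degree $d$ contributes, so linear independence of characters gives (A3).

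No two constituents of $\bar\rho$ differ by one Tate twist. Hence every $\pi$ which contributes at $\mathfrak m$ has a generic parameter.

### 3.2. Reduction at a good prime

Let $w$ lie above a good prime $q$ of hyperspecial level. We recall the geometry from [HT], [TY] and [RSZ].

The variety $Y$ has a smooth model at $w$, carrying a one-dimensional $q$-divisible group $\mathcal G$ of height $N$. The operator $T_{w,i}$ is the sum of the quotients by the subgroups of $\mathcal G[q]$ of order $q^i$. On the geometric special fibre $\bar Y$, the Frobenius $\Phi$ is the quotient by the kernel of Frobenius of $\mathcal G$. The non-ordinary locus $Z\subset\bar Y$ is a smooth proper divisor. It is cut out by the Hasse invariant, so its complement in the minimal compactification is affine.

Let $\mathcal P_q\subset\mathrm{GL}_N(\mathbb Z_q)$ be the stabilizer of a line modulo $q$. The variety $Y'$ of level $\mathcal P_q$ classifies subgroups $C\subset\mathcal G[q]$ of order $q$. It has a semistable model whose special fibre is a union of two smooth divisors $Y_a$ and $Y_b$. On $Y_a\simeq\bar Y$ the group $C$ is the kernel of Frobenius, on $Y_b$ it is generically étale, and $Y_a\cap Y_b=Z$. For both models, nearby cycles compute the cohomology of the generic fibre [LS].

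We work with perfections of these schemes and with finite correspondences between them, which act on étale cohomology. Let $T''_i$ be the correspondence on $Z$ which is generically the sum of the quotients by the étale subgroups of $\mathcal G[q]$ of order $q^i$. The $T''_i$ commute with each other and with $\Phi$. Put
$$P''(X)=\sum_{i=0}^{N-2}(-1)^iq^{i(i+3)/2}T''_iX^{N-2-i}.$$

**Lemma 3.1.**

1. *On the cohomology of $Z$ we have $P_w(X)=(X-\Phi)(X-q\Phi)P''(X)$.*
2. *For a class $x$ on $Y_b$, the class $P''(\Phi)(x|_Z)$ is the restriction of a class on $\bar Y$ which depends Hecke-equivariantly on $x$.*

*Proof.* Define $T'_i$ on $\bar Y$ as we defined $T''_i$ on $Z$. Sort subgroups according to whether they contain the line which becomes connected. This gives
$$T_{w,i}=\Phi T'_{i-1}+q^iT'_i,\qquad T'_i|_Z=\Phi T''_{i-1}+q^iT''_i,$$
and (1) follows by substitution.

For $0\le i\le N-2$, let $S_i$ be the correspondence from $\bar Y$ to $Y_b$ which generically sends $\mathcal G$ to $\sum(\mathcal G/B,B'/B)$. Here $B\subset B'$ run over the étale subgroups of $\mathcal G[q]$ of orders $q^i$ and $q^{i+1}$. Define $S''_i$ from $Z$ to $Y_b$ likewise, with $S''_{-1}=S''_{N-2}=0$.

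On specializing to a generic point of $Z$, one line of the étale part becomes connected. It lies in $B$, or in $B'$ but not in $B$, or not in $B'$. Accordingly
$$S_i|_Z=\Phi S''_{i-1}+q^i\,\mathrm{inc}\circ T''_i+q^{i+1}S''_i,$$
where $\mathrm{inc}$ is the inclusion of $Z$ in $Y_b$. In the sum $\sum_i(-1)^iq^{i(i+1)/2}\Phi^{N-2-i}S_i|_Z$ the terms $S''_i$ cancel, and $\mathrm{inc}\circ P''(\Phi)$ remains. This proves (2). ∎

### 3.3. Vanishing around the middle degree

**Proposition 3.2.**

1. *We have $H^i(Y,\bar{\mathcal L})_{\mathfrak m}=0$ for $i<d$ and for $i=d+1$. The module $H^d(Y,\mathcal L)_{\mathfrak m}=H^d_c(Y,\mathcal L)_{\mathfrak m}$ is free over $\mathcal O$, with reduction $H^d(Y,\bar{\mathcal L})_{\mathfrak m}$.*
2. *If a change of level is a Galois cover whose group $\Delta$ is an abelian $p$-group, this module at the upper level is free over $\mathcal O[\Delta]$.*
3. *We have $H^{d-2}(Z,\bar{\mathcal L})_{\mathfrak m}=H^d(Z,\bar{\mathcal L})_{\mathfrak m}=0$.*
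4. *At the base level, $H^d(Y,\mathcal L)_{\mathfrak m}=0$.*

*Proof.* The first part of the argument is Boyer's [Bo1]. Apply Artin vanishing on the affine complement of $Z$ to the direct image of $\bar{\mathcal L}$. It shows that $H^i(\bar Y,\bar{\mathcal L})\to H^i(Z,\bar{\mathcal L})$ is bijective for $i<d-1$ and injective for $i=d-1$. By Lem. 2.1(2), we can choose $w$ such that no two eigenvalues of $\bar\rho(\mathrm{Frob}_w)$ have ratio $q$. Then Lem. 3.1(1) gives $H^i(Y,\bar{\mathcal L})_{\mathfrak m}=0$ for $i<d$. Dually, $H^i_c(Y,\bar{\mathcal L})_{\mathfrak m}=0$ for $i>d$. The bijection in degree $d-2$ and duality on $Z$ now give (3), for any $w$.

The Borel–Serre boundary of $Y$ is a union of Heisenberg nilmanifolds. The level is prime to $p$, so the cohomology of each of them is the $\lambda$-adic completion of a fixed finitely generated group. For large $p$ it is torsion-free, and we may compute in characteristic zero.

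By Kostant's theorem, the boundary cohomology is a sum of pieces indexed by pairs $a\ne b$ in $\{1,\dots,N\}$. The piece $(a,b)$ lies in degree $d-|a-b|$ or $d-1+|a-b|$. Its Hecke eigenvalues are those of representations $\theta\oplus\sigma\oplus\theta^{c\vee}(-d)$, where the two characters are crystalline and carry the $a$-th and $b$-th Hodge–Tate weights of $\rho$. If this piece contributes at $\mathfrak m$, the two characters reduce to $\bar\rho_0$ and $\bar\rho_2$. For large $p$ they then have the weights of $\rho_0$ and $\rho_2$, so $|a-b|=2r+1\ge3$.

Hence the localized boundary cohomology vanishes in degrees $d-2,\dots,d+1$, and (1) follows. For (2), the localized cohomology is computed by a minimal complex of free $\mathcal O[\Delta]$-modules. By (1) its terms of degree $d\pm1$ are zero.

For (4), only finitely many $\pi$ occur at the base level. Those with generic parameter have pure $r_\pi$, whereas $\rho$ is not pure. For large $p$ none of them is congruent to $\rho$. ∎

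## 4. Monodromy at a good prime

Keep the notation of 3.2. Assume that $q\not\equiv1\pmod p$, and that $\alpha$ and $\beta=q\alpha$ are simple eigenvalues of $\bar\rho(\mathrm{Frob}_w)$. Put
$$H=H^d(Y,\mathcal L)_{\mathfrak m},\qquad H'=H^d(Y',\mathcal L)_{\mathfrak m}.$$
Let $\mathsf n_w=t_w-1$, where $t_w$ generates the pro-$p$ tame inertia at $w$.

Let $\mathcal Z$ be the spherical Hecke algebra at $q$, completed at the ideal defined by $\bar\rho$. Let $\mathcal E$ be the corresponding completion of the Hecke algebra of $\mathcal P_q$, in which $\mathcal Z$ is central. Let $U_0\in\mathcal E$ be the operator
$$(\mathcal G,C)\longmapsto\sum_{B\oplus C=\mathcal G[q]}(\mathcal G/B,\mathcal G[q]/B),$$
and put $U=q^dT_{w,N}U_0^{-1}$. Double cosets give a left $\mathcal E$-module $\mathcal B$ of maps $H\to H'$ and a right $\mathcal E$-module $\mathcal B'$ of maps $H'\to H$. By Bernstein's presentation, both are faithful and free of rank $N$ over $\mathcal Z$, and $U$ has characteristic polynomial $P_w$ on them.

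Let $\eta\in\mathcal E$ be the projector on which $U\equiv\beta$. It has rank one. Choose generators $v$ of $\eta\mathcal B$ and $u$ of $\mathcal B'\eta$ over $\mathcal Z$.

A generic representation with $\mathcal P_q$-fixed vectors is either unramified or has unipotent monodromy of rank one. In the second case the fixed space is a line, on which $U$ acts by the Frobenius eigenvalue at the source of the monodromy. We call such a representation *special* if $\eta$ does not kill it. Its monodromy then maps the $\beta$-line onto the $\alpha$-line.

The maps $u$ and $v$ vanish on special representations. In particular $uv$ is not a unit of $\mathcal Z$: otherwise $\eta$ would be a multiple of $vu$. On an irreducible generic unramified representation, $u$ and $v$ are isomorphisms of lines.

**Proposition 4.1.** *The sequence*
$$0\to H_\beta\xrightarrow{\ v\ }\eta H'_\beta\xrightarrow{\ \mathsf n_w\ }\eta H'_\alpha\xrightarrow{\ u\ }H_\alpha\to0$$
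*is exact. So is the sequence with the same $\eta,u,v$ in which $(w,\beta,\alpha)$ is replaced by $(\bar w,q^d/\alpha,q^d/\beta)$.*

*Proof.* Two idempotents of $\mathcal E$ of rank one which are non-zero on the same special representation are conjugate. So exactness does not depend on the choice of such an idempotent, nor on that of $u$ and $v$. The parahoric subgroups attached to $w$ and $\bar w$ are conjugate, and they define the same special representations. It is therefore enough to treat $w$.

*The outer maps.* On $Y_a-Z$, the correspondence $U_0$ reduces to $q^dT_{w,N}\Phi^{-1}$. Hence the restriction $H'\to H^d(Y_a-Z,\mathcal L)$ intertwines $U$ and $\Phi$. On $H'_\beta$ it is therefore unchanged by composition with $\eta$.

Let $\mathrm{pr}:Y'\to Y$ be the projection. On $H_\beta$, the composite of $\eta\,\mathrm{pr}^*$ with this restriction is the restriction from $\bar Y$ to $\bar Y-Z$. That map is injective modulo $\varpi$, by Prop. 3.2(3). As $\eta\,\mathrm{pr}^*\in v\mathcal Z$, the map $v$ is injective on $H_\beta$ with torsion-free cokernel. By duality and the first paragraph, $u$ maps $\eta H'_\alpha$ onto $H_\alpha$.

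*The middle map.* Put $L=H^{d-1}(Z,\mathcal L)_{\mathfrak m}$. By Prop. 3.2(3), it is free with reduction $H^{d-1}(Z,\bar{\mathcal L})_{\mathfrak m}$. By [RZ], up to a unit $\mathsf n_w$ is the composite
$$H'\xrightarrow{\ \partial\ }L\xrightarrow{\ \iota\ }H'.$$
Here $\iota$ is the Mayer–Vietoris coboundary of $Y_a\cup Y_b$ followed by specialization. The map $\partial$ is the transpose of the same map for the dual coefficients.

Modulo $\varpi$, specialization is injective because $H^{d-2}(Z,\bar{\mathcal L})_{\mathfrak m}=0$. So the kernel of $\iota$ modulo $\varpi$ consists of restrictions of classes of degree $d-1$ on $Y_a$ and $Y_b$. By Lem. 3.1(2) and Prop. 3.2(1), this kernel is killed by $P''(\Phi)$.

We claim that $\iota$ intertwines the $T_{w,i}$ on $L$ with the same elements of $\mathcal Z$ on $H'$. To see this, invert $p$. Consider the compactly supported cohomology of the ordinary locus with coefficients in nearby cycles, at infinite level at $q$. It is parabolically induced from the stabilizer of the connected line ([HT] IV.2). The space $H^d_c(Y_a-Z)$ consists of its $\mathcal P_q$-fixed vectors supported on one double coset. The Bernstein centre preserves supports and commutes with the trace to hyperspecial level, and this trace identifies that space with $H^d_c(\bar Y-Z)$. Since $\iota$ factors through the coboundary $L\to H^d_c(\bar Y-Z)$, the claim follows.

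Decompose $L_\alpha$ into local components for the algebra generated by $\Phi$ and the $T''_i$. On a component which $\iota$ does not kill, the claim shows that $P_w$ reduces to the characteristic polynomial of $\bar\rho(\mathrm{Frob}_w)$. As $\alpha$ is a simple root, Lem. 3.1(1) shows that $P''(\Phi)$ is invertible there. Thus $\iota$ kills some components and is injective modulo $\varpi$ on the sum of the others.

The transposes of $\Phi$ and $T''_i$ are $q^{d-1}\Phi^{-1}$ and $T''_{N-2-i}(T''_{N-2})^{-1}$, so duality respects the components. Hence $\partial(H'_\beta)$ is a sum of components of $L_\alpha$. It follows that $\mathsf n_w:H'_\beta\to H'_\alpha$ has torsion-free cokernel. This remains true after applying $\eta$.

*Conclusion.* After inverting $p$, the sequence is exact on each $\pi$-part. For unramified $\pi_q$, the maps $u,v$ are bijective and $\mathsf n_w=0$. For special $\pi_q$, the outer terms vanish and $\mathsf n_w$ is bijective by (A1) and (A3). All three maps have saturated image, so the sequence is exact. ∎

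## 5. Auxiliary primes

**Lemma 5.1.** *For $j=0,2$ there are disjoint sets $Q_j$ of good primes $q\not\equiv1\pmod p$, each with a chosen place $w$, such that:*

- *we have $|Q_j|=\dim\mathrm{Sel}^\perp(W_j)$,*
- *$\beta=\bar\rho_j(\mathrm{Frob}_w)$ and $\alpha=q^{-1}\beta$ are simple eigenvalues of $\bar\rho(\mathrm{Frob}_w)$, and $\alpha$ belongs to $\bar\rho_1$,*
- *a class in $H^1(K,W_j)$ which satisfies the Selmer conditions away from the chosen places of $Q_j$ lies in $\mathrm{Sel}(W_j)$.*

*Proof.* Apply Lem. 2.1(2) with $q$ of large order and $x$ diagonal. We take $x$ to have the eigenvalues $q^{-1},q^{s+1}$ if $j=0$, and $q^{s-1},q$ if $j=2$. Since $s\ge3$, we can choose the other eigenvalues so that those of $\bar\rho(\gamma)$ are distinct. Then $1$ is a simple eigenvalue of $\gamma$ on $W_j^\vee(1)$.

Let $F=K(\bar\rho,\mu_p)$ and let $\phi\in H^1(K,W_j^\vee(1))$ be non-zero. The central element $-1\in\mathrm{Sp}_n(\mathbb F_p)$ shows that $\phi$ is non-zero on $G_F$. By irreducibility $\phi(G_F)$ spans $W_j^\vee(1)$. After multiplying $\gamma$ by an element of $G_F$, we have $\phi(\gamma)\notin(\gamma-1)W_j^\vee(1)$.

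Chebotarev's theorem now gives a place $w$ of the required kind at which $\phi$ is non-zero. Removing the condition at $w$ lowers the dimension of the dual Selmer group by one. By the Greenberg–Wiles formula it leaves the Selmer group unchanged. We repeat until the dual Selmer group is zero. ∎

Put $Q=Q_0\cup Q_2$. By Lem. 2.1(3), choose a further good prime $q_0\equiv-1\pmod p$ and a place $w_0\mid q_0$ such that
$$\beta=\bar\rho_0(\mathrm{Frob}_{w_0}),\qquad\alpha=\bar\rho_2(\mathrm{Frob}_{w_0})=-\beta$$
are simple eigenvalues of $\bar\rho(\mathrm{Frob}_{w_0})$. Section 4 applies at all these primes. The monodromy of a special representation connects the constituents of $\bar\rho$ as follows.

| prime | at the chosen place | at its conjugate |
|---|---|---|
| $q\in Q_j$ | from $\bar\rho_j$ to $\bar\rho_1$ | from $\bar\rho_1$ to $\bar\rho_{2-j}$ |
| $q_0$ | from $\bar\rho_0$ to $\bar\rho_2$ | from $\bar\rho_0$ to $\bar\rho_2$ |

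A *Taylor–Wiles set of depth $D$* is a set $\Sigma$ of good primes $q\equiv1\pmod{p^D}$. Each comes with a place $w$ and a simple eigenvalue $\theta_w$ of $\bar\rho(\mathrm{Frob}_w)$ which belongs to $\bar\rho_1$. Let $\mathfrak t_\Sigma$ be the space of deformations $\tilde\rho$ of $\bar\rho_1$ to $\mathbb F[\varepsilon]$, with $\tilde\rho^c\simeq\tilde\rho^\vee(-d)$, such that:

- $\tilde\rho$ is Fontaine–Laffaille at $p$ and unramified outside $S\cup\{\ell_0,p\}\cup\Sigma$,
- at the chosen places of $Q$, the eigenvalue $\alpha$ is not deformed,
- at the chosen places of $\Sigma$, $\tilde\rho$ is the sum of a character lifting $\theta_w$ and an unramified representation.

**Lemma 5.2.** *There is an integer $t$ such that, for every $D$, there is a Taylor–Wiles set $\Sigma$ of depth $D$ with $|\Sigma|=t$ and $\dim\mathfrak t_\Sigma=t-|Q|$.*

*Proof.* We follow [CHT] §2.5. Write $\operatorname{End}\bar V=\mathfrak{sp}\oplus\mathfrak{sp}^\perp$ and put $\mathfrak g=\mathfrak{sp}\oplus(\mathfrak{sp}^\perp\otimes\delta)$, where $\delta$ is the character of $K/\mathbb Q$. Then $\mathfrak t_\Sigma$ is a Selmer group in $H^1(\mathbb Q,\mathfrak g)$. Neither $\mathfrak g$ nor $\mathfrak g(1)$ has invariants.

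In the Greenberg–Wiles formula, $p$ and $\infty$ contribute $n(n-1)/2$ and $-n(n-1)/2$. The primes of $S\cup\{\ell_0\}$ contribute $0$, by Lem. 2.2(2). Each prime of $Q$ contributes $-1$ and each prime of $\Sigma$ contributes $1$. Let $t$ be the dimension of the dual Selmer group for $\Sigma=\emptyset$. It suffices to remove any non-zero class $\phi\in H^1(\mathbb Q,\mathfrak g(1))$ with one prime.

Let $F=K(\bar\rho,\mu_{p^D})$. Lem. 2.1(2) with $x$ scalar gives a central element of $\mathrm{Gal}(F/K)$ which acts on $\mathfrak g(1)$ by a scalar different from $1$. So $\phi(G_F)$ spans a non-zero $\mathrm{Sp}_n(\mathbb F_p)$-submodule of $\operatorname{End}\bar V$. This module is a sum of three non-isomorphic irreducibles, and the first diagonal entry is non-zero on each of them.

Choose $\gamma\in G_{K^{\rm ab}}$ acting diagonally on $\bar V$, with distinct eigenvalues different from $1$. After multiplying $\gamma$ by an element of $G_F$, the first diagonal entry of $\phi(\gamma)$ is non-zero. A prime with Frobenius close to $\gamma$, together with the first eigenvalue, removes $\phi$. ∎

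## 6. Congruences

Let $J\subset Q\cup\{q_0\}$ and let $\Sigma$ be a Taylor–Wiles set of depth $D$, possibly empty. For $q\in\Sigma$, let $\Delta_q$ be the quotient of $\mathbb F_q^\times$ of order $p^D$, and put $\Delta=\prod_q\Delta_q$.

Take the level $\mathcal P_q$ at $q\in J$, and $\ker(\mathcal P_q\to\Delta_q)$ at $q\in\Sigma$, where $\mathcal P_q$ maps to $\mathbb F_q^\times$ through its action on the line. Let $H(J,\Sigma)$ be the summand of $H^d(Y,\mathcal L)_{\mathfrak m}$ on which $U\equiv\beta$ at $J$ and $U\equiv\theta_w$ at $\Sigma$.

The local analysis at $\Sigma$ is the usual one ([CHT] §3.1). If $\pi$ contributes, then $r_\pi$ is the sum at $w$ of an unramified representation and a character lifting $\theta_w$. On inertia, this character gives the action of $\Delta_q$. If that action is trivial, $\pi_q$ is unramified and contributes one line. With Prop. 3.2(2), this shows that
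$$H(J,\Sigma)\ \text{is free over }\mathcal O[\Delta],\ \text{of rank }\operatorname{rank}_{\mathcal O}H(J,\emptyset).\tag{3}$$

Consider the algebra generated by $G_K$ on a finite sum of these modules. By (A3) its simple modules are among the $\bar\rho_j$. We write $e_0,e_1,e_2$ for orthogonal primitive idempotents attached to them, with $e_j=0$ if $\bar\rho_j$ does not occur. If a simple eigenvalue of $\bar\rho(\mathrm{Frob}_w)$ belongs to $\bar\rho_j$, the projector onto its generalized eigenspace is conjugate to $e_j$.

### 6.1. The algebra generated by the Galois group

Let $\mathcal M\ne0$ be a lattice, stable under the Galois and Hecke actions, in a finite sum of spaces $H[\pi]$. We assume that each of these $\pi$ contributes to $H(J,\Sigma)$ and is special at some prime of $Q$.

By the table, one constituent of $r_\pi$ contains $\bar\rho_j$ and $\bar\rho_1$ in its reduction, and also $\bar\rho_{2-j}$. So $r_\pi$ is irreducible, and $H[\pi]\simeq r_\pi$ by (A2) and (A3).

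Let $R$ be the $\mathcal O$-algebra generated by the traces of the $r_\pi$. It is the Hecke algebra of $\mathcal M$, and we denote its maximal ideal by $\mathfrak m_R$. Let $A\subset\operatorname{End}\mathcal M$ be the $R$-algebra generated by $G_K$, with radical $\mathfrak r$ and trace $\operatorname{tr}:A\to R$. Then $A/\mathfrak r=\mathbb F\times M_n(\mathbb F)\times\mathbb F$.

Put $A_{ij}=e_iAe_j$. Each $r_\pi(e_j)$ has rank one, so $a=\operatorname{tr}(a)e_j$ for $a\in A_{jj}$ (compare [BC] §1.4). For $\{i,j,l\}=\{0,1,2\}$ we have
$$e_i\mathfrak r^2e_j=\mathfrak m_RA_{ij}+A_{il}A_{lj}.$$

**Lemma 6.1.**

1. *For $j=0,2$, the dual of $A_{1j}/e_1\mathfrak r^2e_j$ embeds in $\mathrm{Sel}(W_j)$. Moreover $\mathsf n_w\in\mathfrak r^2$ at the chosen places of $Q$.*
2. *The space $A_{02}/e_0\mathfrak r^2e_2$ has dimension at most one.*

*Proof.* The dual of $A_{ij}/e_i\mathfrak r^2e_j$ classifies the $A$-modules $X$ which are extensions of $\bar\rho_j$ by $\bar\rho_i$. Such an $X$ is killed by $\mathfrak m_R$, so this dual embeds in $H^1(K,\operatorname{Hom}(\bar\rho_j,\bar\rho_i))$.

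Every finite $A$-module is a subquotient of a power of $\mathcal M$. So $X$ is Fontaine–Laffaille at $p$ and unramified outside $p$ and the level. Above $\Sigma$, inertia acts through $1+\mathfrak m_RA$, hence trivially on $X$. Above $Q\cup\{q_0\}$, the module $X$ can ramify only where the table shows monodromy from $\bar\rho_j$ to $\bar\rho_i$.

For (1), it remains to treat $\ell_0$ and $S$. Above $\ell_0$ every class is unramified, by Lem. 2.2(2). Let $w$ lie above $S$, and twist the Galois action by $\rho_j^{-1}$. Let $e'$ be the projector onto the invariants of prime-to-$p$ inertia, and put $x=1-e'+e'(t_w-1)\in A$. On any $A$-module, $\ker x$ is the space of inertia invariants.

The type $\tau_\ell$ and Lem. 2.2(1) give
$$\operatorname{rank}r_\pi(x)\le\operatorname{rank}\rho(x)=\operatorname{rank}\bar\rho(x).$$
Multiply $x$ by units on both sides so that it is idempotent modulo $\mathfrak r$. Row and column operations then bring it to the form $f+y$, with $f$ idempotent and $y\in(1-f)\mathfrak r(1-f)$. The inequality forces $r_\pi(y)=0$ for all $\pi$, so $y=0$. Hence inertia invariants are exact on $A$-modules, and the class of $X$ is unramified at $w$.

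By Lem. 5.1 the class lies in $\mathrm{Sel}(W_j)$. In particular, at a chosen place of $Q_j$, the element $\mathsf n_w$ kills every such $X$. As it is conjugate to an element of $A_{1j}$, it lies in $\mathfrak r^2$.

In (2), the class lies in $H^1(G_{K,S\cup\{\ell_0,p\}},\bar\omega^{-1}(s))$. Let $F/K$ be the extension cut out by $\omega$. The group $K_{2s-2}(\mathcal O_F[1/S\ell_0])$ is finite by the theorems of Quillen and Borel, and Soulé's Chern class maps it onto $H^2(\mathcal O_F[1/S\ell_0p],\mathbb Z_p(s))$ [So]. So for large $p$ the corresponding $H^2$ of $\bar\omega^{-1}(s)$ vanishes. By the Euler characteristic formula, the $H^1$ is a line. ∎

### 6.2. Level lowering

**Proposition 6.2.** *We have $H(J,\Sigma)=0$ for all $J\subset Q$.*

*Proof.* By (3) we may assume $\Sigma=\emptyset$. We argue by induction on $J$, starting from Prop. 3.2(4). Suppose that $\mathcal M=H(J,\emptyset)\ne0$ and that $H(J-\{q\},\emptyset)=0$, with $q\in Q_j$. Then every $\pi$ in $\mathcal M$ is special at $q$, and 6.1 applies.

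By Prop. 4.1 at $w$ and at $\bar w$, there are $x\in A_{1j}$ and $y\in A_{2-j,1}$ with
$$x\,e_j\mathcal M=e_1\mathcal M,\qquad y\,e_1\mathcal M=e_{2-j}\mathcal M.$$
Lem. 6.1(1) gives $x\in\mathfrak r^2$. Hence
$$e_1\mathcal M\subset\mathfrak m_Re_1\mathcal M+A_{1,2-j}\,y\,e_1\mathcal M\subset\mathfrak m_Re_1\mathcal M.$$
So $e_1\mathcal M=0$. As $x$ and $y$ are bijective on $e_j\mathcal M$ and $e_1\mathcal M$, we get $\mathcal M=0$, a contradiction. ∎

### 6.3. Level raising

**Lemma 6.3.** *We have $H(\{q_0\},\Sigma)\ne0$.*

*Proof.* Let $\mathfrak f$ be the conductor of $\omega$. Let $\mathsf E$ be the Eisenstein series of weight $s+1$ and level $\mathfrak f$ with Galois representation $1\oplus\nu$. The constant terms of $\mathsf E(z)-\mathsf E(q_0z)$ are those of $\mathsf E$ multiplied by $0$ or by $1-\omega(q_0)^{-1}q_0^{-s-1}$ ([BM] §1). They vanish modulo $\varpi$.

By the Deligne–Serre lemma there is a cuspidal eigenform $g$, of level $\mathfrak fq_0$ and character $\omega$, congruent to this series. In particular $a_{q_0}(g)\equiv\nu(\mathrm{Frob}_{q_0})$. For large $p$ no cusp form of level $\mathfrak f$ is congruent to $\mathsf E$, so $g$ is new. Its monodromy at $q_0$ goes from $1$ to $\bar\nu$. At the other primes away from $p$, its inertial type is that of $1\oplus\nu$.

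The base changes of $\Pi$ and $g$ to $K$ are cuspidal. Twisted by $\chi$, they form a generic parameter for $G$ with the Hodge–Tate weights of $\rho$. By (A2) and the choice of the base level, a member of its packet contributes to $H(\{q_0\},\emptyset)$. Now apply (3). ∎

**Proposition 6.4.** *Assume $Q\ne\emptyset$, and put $\mu=\operatorname{rank}_{\mathcal O}H(Q\cup\{q_0\},\emptyset)$. For every $\Sigma$ there is a lattice $\mathcal M$ as in 6.1 such that:*

- *every $\pi$ in $\mathcal M$ is special at all primes of $Q\cup\{q_0\}$,*
- *$e_0\mathcal M$ is non-zero and free over $\mathcal O[\Delta]$, of rank at most $\mu$,*
- *some $\mathsf n\in A_{20}$ induces an isomorphism $e_0\mathcal M\to e_2\mathcal M$.*

*Proof.* Consider the modules $H(J\cup\{q_0\},\Sigma)$ for $J\subset Q$. The maps $u_q,v_q$ attached to different primes commute. For $I\subset Q$, arrange these modules in a cube as follows. In a direction $q\in I$, use $v_q$, placed in degrees $-1,0$. In a direction $q\notin I$, use $u_q$, placed in degrees $0,1$. Let $C^I$ be the total complex. Its terms are free over $\mathcal O[\Delta]$.

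Prop. 4.1 says that monodromy is a quasi-isomorphism from the complex of $v_q$ on one eigenspace to the complex of $u_q$ on another. Monodromy commutes with the maps at the other primes. So for $q\in Q_j$ not in $I$, we have quasi-isomorphisms
$$e_jC^{I\cup\{q\}}\simeq e_1C^I,\qquad e_1C^{I\cup\{q\}}\simeq e_{2-j}C^I.\tag{4}$$
At $w_0$, the outer terms in Prop. 4.1 vanish by Prop. 6.2. So the monodromy at $w_0$ gives an isomorphism
$$e_0C^I\simeq e_2C^I.\tag{5}$$

By (4) and (5), each $e_jC^I$ is quasi-isomorphic to a summand of $C^Q$, which lies in degrees $\le0$. It is also quasi-isomorphic to a summand of $C^\emptyset$, which lies in degrees $\ge0$. Its derived reduction to $\mathbb F$ is thus concentrated in degree $0$. Hence $e_jC^I$ is quasi-isomorphic to a free $\mathcal O[\Delta]$-module in degree $0$.

Suppose that $e_0C^I$ is acyclic for every $I$. As $Q\neq\emptyset$, (4) and (5) show that every $C^I$ is acyclic. The identity in degree $0$ maps the complex of $u_q$ to that of $v_q$, and its cone is the complex of $u_qv_q$ up to homotopy. So the Koszul complex of the $u_qv_q$ on $H(\{q_0\},\Sigma)$ is acyclic. These operators are topologically nilpotent, and this contradicts Lem. 6.3.

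Choose $I$ with $e_0C^I$ not acyclic, and put $\mathcal M=H^0(C^I)$. After inverting $p$, this is the part of $H(Q\cup\{q_0\},\Sigma)$ which is special at all primes of $Q$. It is special at $q_0$ by Prop. 6.2. The bound on the rank follows from (3), and the last assertion from (5). ∎

## 7. The main result

**Theorem 7.1.** *We have $\mathrm{Sel}(\bar V)=0$.*

*Proof.* Put $h=\dim\mathrm{Sel}(W_2)$. By (2) we have $|Q|=h+\dim\mathrm{Sel}(\bar V)$. We must show that $|Q|\le h$, and we may assume $Q\ne\emptyset$.

Take $\Sigma$ of depth $D$ as in Lem. 5.2, and $\mathcal M$ and $\mathsf n$ as in Prop. 6.4. Put $\mathcal M_0=e_0\mathcal M$. Let $\mathfrak I\subset R$ be the ideal generated by the $\operatorname{tr}(A_{ij}A_{ji})$ for $i\ne j$. It defines the reducible locus. From now on only $D$ varies.

*Step 1: the reducible locus is small.* The algebra $A$ maps onto $R/\mathfrak I\times M_n(R/\mathfrak I)\times R/\mathfrak I$ ([BC] §1.5). This gives Fontaine–Laffaille deformations $\tilde\rho_j$ of the $\bar\rho_j$ to $R/\mathfrak I$. By the table, they are unramified above $Q\cup\{q_0\}$.

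For $j=0,2$, the character $\tilde\rho_j\rho_j^{-1}$ has pro-$p$ image. It is unramified at $\Sigma$ because $\theta_w$ belongs to $\bar\rho_1$. It is unramified at $p$ by Fontaine–Laffaille theory, and at $S\cup\{\ell_0\}$ because $p$ is large. As $p$ does not divide the class number of $K$, we get $\tilde\rho_j=\rho_j$.

At each prime of $Q\cup\{q_0\}$, the Frobenius eigenvalues in $R$ which lift $\beta$ and $\alpha$ have ratio exactly $q$. At $q_0$, this shows that $\mathfrak I$ contains $1-\omega(q_0)q_0^{s+1}\neq0$. So $\varpi^a\in\mathfrak I$ for some $a$ independent of $D$. At a prime of $Q$, it shows that the eigenvalue of $\tilde\rho_1$ lifting $\alpha$ lies in the image of $\mathcal O$.

The ring $R/\mathfrak I$ is generated by the traces of $\tilde\rho_1$. Its tangent space over $\mathcal O$ therefore embeds in $\mathfrak t_\Sigma$. Hence
$$\mathfrak m_R=(\varpi,x_1,\dots,x_{t-|Q|})+\mathfrak I\tag{6}$$
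for some $x_i\in\mathfrak m_R$.

*Step 2: the reducible locus is cut out by $h+1$ equations.* By Lem. 6.1 and Nakayama's lemma, there are $b_0\in A_{02}$ and $b_1,\dots,b_h\in A_{12}$ such that
$$A_{12}=\sum_{i\ge1}Rb_i+A_{10}b_0,\qquad A_{02}=Rb_0+\sum_{i\ge1}A_{01}b_i.$$

The isomorphisms $r_\pi^c\simeq r_\pi^\vee(-d)$ define an $R$-linear anti-automorphism of $A$ which preserves the trace. It sends $e_j$ to a conjugate of $e_{2-j}$. Correcting it by units, we obtain bijections $b\mapsto b'$ from $A_{12}$ to $A_{01}$ and $z\mapsto z'$ from $A_{21}$ to $A_{10}$, with $\operatorname{tr}(b'z')=\operatorname{tr}(bz)$. It follows that
$$\mathfrak I=\operatorname{tr}(b_0A_{20})+\sum_{i\ge1}\operatorname{tr}(b_iA_{21}).$$

Put $f_0=\operatorname{tr}(b_0\mathsf n)$ and $f_i=\operatorname{tr}(b_i'b_i\mathsf n)$ for $i\ge1$. These elements lie in $\mathfrak m_R$. For every $y\in A_{20}$, the operator $\mathsf n^{-1}y$ is an endomorphism of $\mathcal M_0$. So for $y\in A_{20}$ and $z\in A_{21}$, we have on $\mathcal M_0$
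$$\operatorname{tr}(b_0y)=f_0\cdot\mathsf n^{-1}y,\qquad\operatorname{tr}(b_iz)^2=b_i'b_izz'=f_i\cdot\mathsf n^{-1}zz'.$$
Thus the $(h+1)$-th power of any element of $\mathfrak I$ kills $\mathcal M_0/(f_0,\dots,f_h)\mathcal M_0$.

*Step 3: comparison.* Let $\mathfrak a\subset\mathfrak m_R$ be the ideal generated by the $f_i$ and the $x_i$. It has
$$\kappa=h+1+t-|Q|$$
generators. Let $1+y_1,\dots,1+y_t$ generate the cyclic factors of $\Delta$, and let $\mathfrak b=(\varpi,y_1,\dots,y_t)$ be the maximal ideal of $\mathcal O[\Delta]$. The $y_i$ act through $\mathfrak m_R$, since $\Delta$ acts through traces of inertia.

By (6) and Step 2, the $a(h+1)$-th powers of $\varpi$ and of the $y_i$ kill $\mathcal M_0/\mathfrak a\mathcal M_0$. This quotient has at most $\mu$ generators over $\mathcal O[\Delta]$. So its length is at most
$$C=\mu\,(a(h+1))^{t+1},$$
which is independent of $D$. Consequently $\mathcal M_0/\mathfrak a^l\mathcal M_0$ has length at most $Cl^\kappa$ for every $l\ge1$.

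The module $\mathcal M_0/\mathfrak b\mathcal M_0$ has length at most $\mu$. So $\mathfrak a^\mu\mathcal M_0\subset\mathfrak b\mathcal M_0$, and $\mathfrak a^{\mu D}\mathcal M_0\subset\mathfrak b^D\mathcal M_0$. On the other hand, $\mathcal M_0$ is free and non-zero over $\mathcal O[\Delta]$. The ring $\mathcal O[\Delta]/\mathfrak b^D$ is the quotient of $\mathcal O[[y_1,\dots,y_t]]$ by the $D$-th power of its maximal ideal. Therefore
$$\binom{D+t}{t+1}\le\operatorname{length}(\mathcal M_0/\mathfrak b^D\mathcal M_0)\le C(\mu D)^\kappa.$$
Letting $D$ tend to infinity gives $t+1\le\kappa$, that is, $|Q|\le h$. ∎

*Proof of Thm. 1.3.* The $\varpi$-torsion of $H^1(\mathbb Q,V/\Lambda)$ is $H^1(\mathbb Q,\bar V)$. Take a class in it which lies in $H^1_f(\mathbb Q,V/\Lambda)$. It is unramified at every $\ell\ne p$, because $(V/\Lambda)^{I_\ell}$ is divisible by Lem. 2.2(1). At $p$ it is the reduction of a crystalline class, hence Fontaine–Laffaille. So its restriction to $K$ lies in $\mathrm{Sel}(\bar V)=0$. As $p$ is odd, the class is zero. This proves $H^1_f(\mathbb Q,V/\Lambda)=0$.

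Hence $H^1_f(\mathbb Q,V)$ and the Tate–Shafarevich group of $\Lambda$ vanish. That of $\Lambda^\vee(1)$ is dual to the latter [Fl]. By Poitou–Tate duality ([FP] II.2.2),
$$\dim H^1_f(\mathbb Q,V^\vee(1))=\dim H^1_f(\mathbb Q,V)+\#\{h_i\ge0\}-n/2=r.$$

The functional equation relates the value at $z=0$ of $\prod_{h_i<s/2}\Gamma_{\mathbb C}(z-h_i)\,L(V,z)$ to a value in the region of absolute convergence. This value is finite and non-zero. The gamma factors have a pole of order $r$ at $0$, so $\operatorname{ord}_{z=0}L(V,z)=r$. ∎

*Proof of Thm. 1.1 and Cor. 1.2.* The representation $\pi$ of $\mathrm{GSp}(4)$ transfers to a cuspidal representation of $\mathrm{GL}(4)$, and $W_\lambda$ is symplectic with odd multiplier. By [We] Thm. 1.2, the residual image contains $\mathrm{Sp}_4(\mathbb F_p)$ for all but finitely many $\lambda$.

The representation $V=W_\lambda(m)$ has weight $k+k'+3-2m$ and Hodge–Tate weights
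$$-m,\qquad k'+1-m,\qquad k+2-m,\qquad k+k'+3-m.$$
None of them is zero. We have $r=1$ if $1\le m\le k'$, and $r=2$ if $m<0$. So Thm. 1.3 applies.

The Hodge filtration of the motive in [Le] jumps at $1,-k',-k-1,-k-k'-2$. Its realization is therefore $W_\lambda^\vee(-1)$ for a suitable finite order twist of $\pi$. This is the case $m=2$, and the hypotheses of [Le] imply $k'\ge2$. ∎
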